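\documentclass[10pt]{article}
\usepackage[top=0.9in,bottom=1.1in,left=1.05in,right=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm,enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{assu}{Assumption}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\bX}{\bm{X}}
\newcommand{\bx}{\bm{x}}
\newcommand{\bY}{\bm{Y}}
\newcommand{\by}{\bm{y}}
\newcommand{\bz}{\bm{z}}
\newcommand{\bW}{\bm{W}}
\newcommand{\bG}{\bm{G}}
\newcommand{\balpha}{\bm{\alpha}}
\newcommand{\bgamma}{\bm{\gamma}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\MCA}{\mathcal{A}}
\newcommand{\MCF}{\mathcal{F}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\eps}{\epsilon}
\newcommand{\transpose}{^{\operatorname{T}}}
\newcommand{\Val}{\mathsf{Value}}
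\newcommand{\Roll}{\mathsf{Rollout}}
\newcommand{\Resp}{\mathsf{Respond}}
\newcommand{\Fore}{\mathsf{Forecast}}

\title{Nested Fictitious Play Overcomes the Curse of Many Players\\ in Stochastic Differential Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Stochastic differential games with many asymmetric players are the target of deep fictitious play and related algorithms, but the known guarantees do not control the total work as the number $N$ of players grows. In this paper, we prove that an $\eps$-Nash equilibrium can be computed with a number of evaluations of the cost functions that does not depend on $N$. The players steer a Brownian state through bounded drifts, and their state costs are arbitrary bounded measurable functions of the whole state. No symmetry, monotonicity, potential structure, weak interaction or short horizon is assumed. The equilibrium is in pure closed-loop strategies, is subgame perfect, and recalls only the last $O(\eps^2)$ units of time. The algorithm uses $\exp(O(\eps^{-7}\log(1/\eps)))$ evaluations, and we show that every algorithm needs $2^{\eps^{-1/43}}$. By contrast, one-shot $N$-player games require $2^{\Omega(N)}$ evaluations at constant accuracy.
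\end{abstract}

\section{Introduction}

Neural networks and Monte Carlo methods have brought many high-dimensional equations within numerical reach. Stochastic differential games are a demanding test for these methods. Such games describe competition among banks, insurers or producers, and each new player adds both a coordinate to the state and an equation to the system that characterizes the Nash equilibrium.

Grid methods for this system take time exponential in the number $N$ of players. Mean-field approximations require each player to have little influence on any other. Deep fictitious play \cite{HaHu} was designed for the remaining games, those with many asymmetric players, and Han, Hu and Long \cite{HaHuLo} proved its convergence. Their constants involve Lipschitz bounds on the vector of all costs and a bound on the gradients of the value functions, and their conclusion is conditional on small training losses. The underlying question thus remained open: can an approximate equilibrium of a general $N$-player game be found with work that grows moderately in $N$? For one-shot games the answer is no. With two actions per player, constant accuracy takes $2^{\Omega(N)}$ payoff evaluations \cite{Ba,Ru16}.

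We show that in continuous time the answer is yes. The algorithm has two steps.
\begin{enumerate}
\item[I.] Decomposition. The horizon is cut into short blocks, which are solved backward in time. Each block is a game whose terminal cost is the value of the later blocks. This value has no useful regularity, so the block solver must accept any bounded measurable terminal cost.
\item[II.] Nested fictitious play. At each time step of a block, the players run a best-response iteration and stop it at a random stage. The result is a public \emph{forecast} of their actions. The forecasts drive an auxiliary state, the \emph{guide}, and the players best respond to the guide.
\end{enumerate}
The iteration in Step II need not converge. Stopping it at a random stage makes the forecast almost unbiased, so each player's cumulative action stays close to her cumulative forecast by the law of large numbers. She repays the small difference at the end of the block, which puts the true state \emph{exactly} on the guide. For this reason the costs need no continuity. Step II has no counterpart in a one-shot game, where there is no time over which errors can average out.

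\medskip
\noindent\textbf{Related literature.} Fictitious play goes back to Brown \cite{Br}. The convergence theorem of \cite{HaHuLo} was recently extended to fully coupled forward-backward systems in \cite{AnAnLj}. Estimates for closed-loop equilibria that are uniform in $N$ are known under monotonicity or for short horizons \cite{CiRe1,CiRe2,CiJaRe}, and learning guarantees are available for linear-quadratic games with an approximate potential \cite{PlZh}. Multilevel Picard methods solve semilinear equations at polynomial cost under a dimension-free Lipschitz condition \cite{HuJeKr}, but can fail for Bellman equations \cite{HuNg}. In discrete time, equilibrium computation is PPAD-hard for graphical games of degree three \cite{Ru18} and for mean-field games \cite{YaGoHe}; see also \cite{FoGoKa} for Markov games. We know of no earlier algorithm for the games considered here whose guarantee is subexponential in $N$.

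Several of our tools are borrowed. Control with a guide is due to Krasovskii and Subbotin \cite{KrSu}, and Averboukh \cite{Av} combined it with public signals to construct approximate equilibria. Replacing a fixed point by the uniform distribution on an orbit is the \emph{expected fixed point} of Zhang, Anagnostides, Farina and Sandholm \cite{ZhAnFaSa}. Recursive sampling at a cost independent of the state space comes from Kearns, Mansour and Ng \cite{KeMaNg}, and our nesting was suggested by the swap regret algorithms of \cite{DaDaFiGo,PeRu}. Deviations are evaluated by the change of measure in \cite{HaLePe}. The lower bound adapts the recursively locked oracles of \cite{BeVa,HalHar} and an averaging argument of Lacker \cite{La}.

\medskip
\noindent\textbf{Main contribution.} 1. We compute a subgame-perfect $\eps$-Nash equilibrium with $\exp(O(\eps^{-7}\log(1/\eps)))$ evaluations of the data, whatever the number of players and the dimension of the state (Theorem~\ref{thm_main}). The result holds on every horizon and for arbitrary bounded state costs. 2. We prove that every algorithm needs $2^{\eps^{-1/43}}$ evaluations, already for $N\le\eps^{-2}$ (Theorem~\ref{thm_lower}). The worst-case number of evaluations is therefore $\exp(\eps^{-\Theta(1)})$, and no algorithm is polynomial in $N$ and $1/\eps$ jointly.

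These are results about complexity, and the dependence on $\eps$ rules out practical use of the algorithm as stated. Our strategies have a short memory, so they are not Markovian. We do not claim that they approximate the Markovian equilibrium studied in \cite{HaHuLo}.

\medskip
Section~\ref{sec_form} sets up the game, and Section~\ref{sec_alg} describes the two steps of the algorithm. The analysis is in Section~\ref{sec_analysis} and the lower bound in Section~\ref{sec_lower}. Section~\ref{sec_conc} concludes.

\section{Mathematical Formulation}\label{sec_form}

We use the following conventions.
\begin{itemize}
\item Boldface denotes states and objects collected over all players. The superscript $i$ selects player $i$, and $-i$ selects the others.
\item The symbols $|\cdot|$, $\|\cdot\|_S$, $\|\cdot\|_F$ and $\|\cdot\|_p$ denote the Euclidean, spectral, Frobenius and $L^p$ norms.
\item The constant $C$ may change from line to line. It depends only on the horizon $T$ and on the constant $L$ in Assumption~\ref{assu}.
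\end{itemize}

The $N$ players control a common state in $\RR^n$,
\begin{equation}\label{eq_state}
\ud\bX_t=\Gamma\balpha_t\ud t+\Sigma\ud\bW_t,\qquad \Gamma\balpha:=\sum_{i=1}^N\Gamma^i\alpha^i,\qquad \bX_0=\bx_0 .
\end{equation}
Here $\bW$ is an $n$-dimensional Brownian motion, $\Sigma\in\RR^{n\times n}$ is invertible, $\Gamma^i\in\RR^{n\times d}$, and $\alpha^i_t\in\MCA^i\subset\RR^d$.

Let $(\MCF_t)$ be the filtration of the canonical process $\bX$, completed under the law of $\bx_0+\Sigma\bW$. A (closed-loop) \emph{strategy} of player $i$ is an $\MCA^i$-valued progressively measurable process. The players therefore observe the state, but not each other's actions. Girsanov's theorem gives each profile $\balpha$ a unique law $\PP^{\balpha}$ under which \eqref{eq_state} holds, and all these laws are equivalent. Player $i$ minimizes
\begin{equation*}
J^i_t(\balpha)=\EE^{\balpha}\Big[\int_t^T\big(c^i(s,\bX_s,\alpha^i_s)+f^i(s,\bX_s,\balpha^{-i}_s)\big)\ud s+g^i(\bX_T)\,\Big|\,\MCF_t\Big].
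\end{equation*}

\begin{defn}
A profile $\balpha$ is an \emph{$\eps$-Nash equilibrium} if
\begin{equation}\label{eq_nash}
J^i_t(\balpha)\le J^i_t(\beta,\balpha^{-i})+\eps\quad\text{for every player $i$ and every strategy $\beta$ of that player}
\end{equation}
holds at $t=0$. It is \emph{subgame perfect} if \eqref{eq_nash} holds almost surely at every $t\in[0,T]$.
\end{defn}

\begin{assu}\label{assu}
There is $L\ge1$ such that the following hold for every $i$.
\begin{enumerate}[(1)]
\item The set $\MCA^i$ is compact, $\{|u|\le1/L\}\subset\MCA^i\subset\{|u|\le1\}$, and $\|\Sigma^{-1}\Gamma^i\|_S\le L$.
\item The functions $c^i$, $f^i$ and $g^i$ are Borel measurable and bounded in absolute value by $L$.
\item The control cost $c^i$ is continuous in the action, and
\[
|c^i(t,\bx,u)-c^i(s,\by,u)|\le L|t-s|^{1/2}+|\Lambda^i(\bx-\by)|
\]
for a matrix $\Lambda^i$ with $\|\Lambda^i\Sigma\|_F\le L$ and $|\Lambda^i\Gamma\balpha|\le L$ for all action profiles $\balpha$.
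\end{enumerate}
\end{assu}

\begin{rem}
The usual model with private states and common noise,
\[
\ud X^i_t=\alpha^i_t\ud t+\sigma\ud W^i_t+\sigma_0\ud W^0_t,\qquad \sigma>0,
\]
is obtained by taking $\Sigma$ to be the square root of the covariance matrix. Condition (3) holds if $c^i$ is $1/2$-H\"older in time and Lipschitz in $x^i$ and in an average $\sum_jw_{ij}x^j$ with $\sum_j|w_{ij}|\le1$. The constant $L$ is then independent of $N$. Only boundedness is asked of $f^i$ and $g^i$. Bounded mean-field and network interactions are covered, and so are discontinuous costs that depend strongly on every player.
\end{rem}

Replacing $\bX$ by $\Sigma^{-1}\bX$ preserves Assumption~\ref{assu}, so \emph{we take $\Sigma=I$ from now on}. Fix a Borel selection
\begin{equation}\label{eq_a}
a^i(t,\bx,p)\in\operatorname*{arg\,min}_{u\in\MCA^i}\{p\cdot u+c^i(t,\bx,u)\},\qquad p\in\RR^d .
\end{equation}
This is a problem in dimension $d$ for a single player. A \emph{call} is one evaluation, at one point, of one of the collections $\bm c$, $\bm f$, $\bm g$, $\bm a$. We work with exact real numbers.

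\section{Algorithm}\label{sec_alg}

The algorithm depends on an integer $q\ge4L$, through
\begin{equation}\label{eq_param}
B=q^2,\qquad \theta=q^{-2},\qquad K=q^5,\qquad R=q^4,\qquad M=q^3,\qquad S=dq^9 .
\end{equation}
There will be $B$ blocks, $K$ steps per block and $R+1$ sub-steps per step. The last fraction $\theta$ of each block is reserved for repayment. The numbers $M$ and $S$ count stages and Monte Carlo samples.

\subsection{Step I: Decomposition into Blocks}

Let $H=T/B$ and $T_b=bH$. We construct a profile $\balpha^*$ whose actions in the block $[T_b,T_{b+1})$ depend only on the path of $\bX$ in that block. We also construct randomized procedures $\Val_b(\bx)$ with outputs in $\RR^N$.

Set $\Val_B(\bx)=\bm g(\bx)$. Once $\Val_{b+1}$ is available, Step II defines the play in block $b$. The procedure $\Val_b(\bx)$ then draws a uniform time $\tau$ in the block, simulates the block from $\bX_{T_b}=\bx$, and returns
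\[
H\,(\bm c+\bm f)(\tau,\bX_\tau,\balpha^*_\tau)+\Val_{b+1}(\bX_{T_{b+1}}).
\]
By induction, each component of the output is bounded by $C_0:=L(2T+1)$, and its mean $V^i_b(\bx)$ is the cost of $\balpha^*$ to player $i$ from $(T_b,\bx)$.

\subsection{Step II: Solving Each Block via Nested Fictitious Play}

Fix a block $b$ and its initial state $\bx$; we omit both from the notation. Put
\[
h=\frac{(1-\theta)H}{K},\qquad \delta=\frac{h}{R+1},\qquad t_k=T_b+kh,\qquad t_{k,r}=t_k+r\delta .
\]
We call $[t_{k,0},t_{k,1})$ the \emph{window} of step $k$.

The following procedures are defined by backward recursion in $k$. Each invocation uses fresh random numbers, and each $\bG$ or $\bG_s$ is a fresh standard Gaussian vector in $\RR^n$.

\begin{itemize}
\item $\Roll_k(\by)$ simulates the guide to the end of the block. If $k=K$, return $\Val_{b+1}(\by+\sqrt{\theta H}\,\bG)$. Otherwise set $\bgamma=\Fore_k(\by)$ and return
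\[
\Roll_{k+1}\big(\by+R\delta\,\Gamma\bgamma+\sqrt h\,\bG\big).
\]
\item $\Resp_{k,r}(\bz)$, for $1\le r\le R$, estimates the gradients and minimizes. Put $\tau_r=h-r\delta$. For $s=1,\dots,S$, compute $\bm v_s=\Roll_{k+1}(\bz+\sqrt{\tau_r}\,\bG_s)$. Set
\begin{equation}\label{eq_phat}
\hat p^i=\frac1{S\sqrt{\tau_r}}\sum_{s=1}^Sv^i_s\,(\Gamma^i)\transpose\bG_s ,
\end{equation}
and return the profile $(a^i(T_b,\bx,\hat p^i))_{i\le N}$.
\item $\Fore_k(\by)$ iterates the response. Draw $m$ uniformly from $\{0,\dots,M-1\}$. Starting from $\bgamma^{(0)}=0$, run the Markov chain
\begin{equation}\label{eq_chain}
\bgamma^{(j+1)}=\Resp_{k,r}\big(\by+R\delta\,\Gamma\bgamma^{(j)}+\sqrt{r\delta}\,\bG\big),
\end{equation}
with a fresh uniform $r\in\{1,\dots,R\}$ at each stage. Return $\bgamma^{(m)}$.
\end{itemize}

A transition of \eqref{eq_chain} evaluates the previous stage's profile and then minimizes the Hamiltonians, as in the policy update of \cite{HaHuLo}. Here the update concerns a single time step, and the output is a sample from the empirical distribution of the stages.

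\medskip
\noindent\textbf{The strategies.} From the observed path and the \emph{prescribed} actions, the players form
\begin{equation}\label{eq_innov}
\bW_t=\bX_t-\bx_0-\int_0^t\Gamma\balpha^*_s\ud s .
\end{equation}
The actions will be piecewise constant, so the integral is a finite sum. Only increments of $\bW$ within the current block are used. Start with the guide $\bY_0=\bX_{T_b}$ and the balances $e^i_0=0$. For $k=0,\dots,K-1$, proceed as follows.
\begin{enumerate}[(a)]
\item In the window, everyone plays $0$. At its end, compute $\bgamma_k=\Fore_k(\bY_k)$ and define
\[
\bz_t=\bY_k+R\delta\,\Gamma\bgamma_k+\bW_t-\bW_{t_k},\qquad t\in[t_{k,1},t_{k+1}].
\]
\item At time $t_{k,r}$, for $1\le r\le R$, compute $\hat\balpha_{k,r}=\Resp_{k,r}(\bz_{t_{k,r}})$. On $[t_{k,r},t_{k,r+1})$, player $i$ plays
\[
\alpha^{*,i}_t=\begin{cases}\hat\alpha^i_{k,r}&\text{if }|e^i_k|\le\theta H/(2L)\quad\text{(she \emph{responds})},\\ \gamma^i_k&\text{otherwise}\quad\text{(she \emph{follows the forecast})}.\end{cases}
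\]
\item Set $\bY_{k+1}=\bz_{t_{k+1}}$ and $e^i_{k+1}=e^i_k+\int_{t_{k,1}}^{t_{k+1}}(\alpha^{*,i}_t-\gamma^i_k)\ud t$.
\end{enumerate}
On the remaining interval $[t_K,T_{b+1})$, player $i$ repays her balance by playing $-e^i_K/(\theta H)$.

\medskip
\noindent\textbf{The random numbers.} No external randomization is needed. Let $w$ be the first coordinate of $\bW$. As $[s,s']$ ranges over the dyadic subintervals of the window of step $k$, the L\'evy--Ciesielski coefficients
\[
(2w_{(s+s')/2}-w_s-w_{s'})/\sqrt{s'-s}
\]
are independent standard Gaussians under $\PP^{\balpha^*}$. They are independent of the total increment of $\bW$ over the window and of all increments outside it. Split them into $R+1$ infinite sequences. These supply the random numbers for the invocation in (a) and the $R$ invocations in (b), including all their recursive calls.

Thus $\balpha^*$ is a pure closed-loop profile, which every player can compute on her own. When $\Val_b$ simulates a block, it uses fresh draws in place of these coefficients. By the independence just stated, this changes neither the law of $(\bX_\tau,\balpha^*_\tau)$ nor the law of $\bX_{T_{b+1}}$, and only these two laws enter its mean.

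\section{Convergence Analysis}\label{sec_analysis}

Section~\ref{sec_forecast} shows that the state meets the guide and that the players respond most of the time. Section~\ref{sec_error} controls the error in the estimated gradients. Section~\ref{sec_nash} combines the two. Throughout, Assumption~\ref{assu} holds and $\PP=\PP^{\balpha^*}$. Under $\PP$, the process $\bW$ in \eqref{eq_innov} is a Brownian motion. It generates the same filtration as $\bX$, because each action is determined by $\bx_0$ and the earlier path of $\bW$.

\subsection{Analysis of the Forecasts}\label{sec_forecast}

We use the following inequality of Pinelis \cite[Theorem~3.5]{Pi}. If a martingale $(\mathcal M_k)_{k\le K}$ in a Euclidean space starts at $0$ and has increments of norm at most $\kappa$, then
\begin{equation}\label{eq_pinelis}
\PP\Big(\max_k|\mathcal M_k|\ge x\Big)\le2\exp\big(-x^2/(2K\kappa^2)\big).
\end{equation}

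\begin{thm}\label{thm_forecast}
In every block, the following hold.
\begin{enumerate}[(1)]
\item On every path, the prescribed actions lie in the action sets, and
\begin{equation}\label{eq_sync}
\bX_{T_{b+1}}=\bY_K+\bW_{T_{b+1}}-\bW_{t_K}.
\end{equation}
\item Let $E^i_b$ be the event that player $i$ follows the forecast at some step of block $b$. Then
\[
\PP(E^i_b\mid\MCF_{T_b})\le2e^{-q/(288L^2)}.
\]
\end{enumerate}
\end{thm}

\begin{proof}
(1) A balance changes by at most $2h$ in one step, and stops changing once its norm exceeds $\theta H/(2L)$. Since $2h\le2H/K\le\theta H/(2L)$, we have $|e^i_K|\le\theta H/L$. The repayment action thus has norm at most $1/L$ and belongs to $\MCA^i$. All other actions are either $0$ or values of $a^i$. By \eqref{eq_innov} and induction, $\bX_{t_k}=\bY_k+\Gamma\bm e_k$. The repayment contributes the total drift $-\Gamma\bm e_K$, which gives \eqref{eq_sync}.

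(2) The responses $\hat\balpha_{k,r}$ are computed whether or not they are played. Put
\[
D_k=\delta\sum_{r=1}^R(\hat\alpha^i_{k,r}-\gamma^i_k),\qquad |D_k|\le2h .
\]
Condition on $\MCF_{t_k}$, and let $(\bgamma^{(j)})$ be the chain \eqref{eq_chain} with $\by=\bY_k$. The forecast $\bgamma_k$ has the law of $\bgamma^{(m)}$ with $m$ uniform. The increment $\bW_{t_{k,r}}-\bW_{t_k}$ is $\mathcal N(0,r\delta I)$ and independent of $\bgamma_k$, and $\Resp_{k,r}$ has its own random numbers. Hence, for uniform $r$, the profile $\hat\balpha_{k,r}$ arises from $\bgamma_k$ by one more transition of the chain. It therefore has the law of $\bgamma^{(m+1)}$. Averaging over $m$ gives a telescoping sum:
\begin{equation}\label{eq_bias}
\big|\EE[D_k\mid\MCF_{t_k}]\big|=\frac{R\delta}{M}\Big|\EE\big[\gamma^{(M),i}-\gamma^{(0),i}\mid\MCF_{t_k}\big]\Big|\le\frac hM .
\end{equation}

Let $\mathcal M_k=\sum_{j<k}(D_j-\EE[D_j\mid\MCF_{t_j}])$. This is a martingale with increments of norm at most $3h$. Up to and including the first index at which the balance exceeds the threshold, $e^i_k=\sum_{j<k}D_j$. On $E^i_b$, \eqref{eq_bias} and $q\ge4L$ therefore give
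\[
\max_k|\mathcal M_k|\ge\frac{\theta H}{2L}-\frac HM\ge\frac{\theta H}{4L}.
\]
Since $Kh^2\le H^2/K$ and $\theta^2K=q$, the claim follows from \eqref{eq_pinelis}.
\end{proof}

\subsection{Numerical Error Analysis}\label{sec_error}

Fix a player $i$. Let $\xi_b$ be the integral of $c^i+f^i$ over block $b$, evaluated along $\balpha^*$. Define
\[
\xi=\sum_{b<B}\xi_b+g^i(\bX_T),\qquad \zeta=\sum_{b<B}\EE[\xi_b\mid\MCF_{T_b}]+g^i(\bX_T).
\]
The first variable is her realized cost. The difference $\xi-\zeta$ is a sum of $B$ martingale differences, and $|\xi_b|\le2LH$. Hence
\begin{equation}\label{eq_xizeta}
\|\xi-\zeta\|_2\le2LH\sqrt B\le C/q .
\end{equation}
Since $|\zeta|\le C_0$, martingale representation gives
\begin{equation}\label{eq_rep}
\zeta=\EE\zeta+\int_0^TZ_t\cdot\ud\bW_t,\qquad \EE\int_0^T|Z_t|^2\ud t\le C_0^2 .
\end{equation}
Put $p_t=(\Gamma^i)\transpose Z_t$. Let $\mathcal S$ be the union, over all blocks and steps, of the intervals $[t_{k,1},t_{k+1})$. For $t\in[t_{k,r},t_{k,r+1})\subset\mathcal S$, let $\hat p_t$ be the vector \eqref{eq_phat} computed for player $i$ at time $t_{k,r}$.

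\begin{thm}\label{thm_error}
We have $\displaystyle\int_{\mathcal S}\|p_t-\hat p_t\|_2\ud t\le C/q$.
\end{thm}

\begin{proof}
We first identify $Z$. For $t$ in block $b$, the martingales $\EE[\zeta\mid\MCF_t]$ and $\EE[V^i_{b+1}(\bX_{T_{b+1}})\mid\MCF_t]$ differ by an $\MCF_{T_b}$-measurable variable. Let $U_k(\by)$ be the mean of the $i$th component of $\Roll_k(\by)$.

By \eqref{eq_sync}, the sequence $\bY_0,\dots,\bY_K,\bX_{T_{b+1}}$ is a Markov chain with exactly the transitions simulated by $\Roll$. The responses and the balances do not enter these transitions. Therefore
\[
\EE[V^i_{b+1}(\bX_{T_{b+1}})\mid\MCF_{t_{k+1}}]=U_{k+1}(\bY_{k+1}).
\]
On $[t_{k,1},t_{k+1}]$, the process $\bz_t$ has the increments of $\bW$ and ends at $\bY_{k+1}$. The function $u(\tau,\bz)=\EE U_{k+1}(\bz+\sqrt\tau\bG)$ is a smooth solution of the heat equation for $\tau>0$, because $U_{k+1}$ is bounded and measurable. It\^o's formula gives
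\begin{equation}\label{eq_Z}
Z_t=\nabla u(t_{k+1}-t,\bz_t),\qquad \nabla u(\tau,\bz)=\tau^{-1/2}\,\EE\big[U_{k+1}(\bz+\sqrt\tau\bG)\,\bG\big].
\end{equation}
The gradient also solves the heat equation, so this version of $Z$ is a square-integrable martingale on $[t_{k,1},t_{k+1})$.

\emph{Sampling error.} The random numbers used at $t_{k,r}$ are independent of $(\bX_{T_b},\bz_{t_{k,r}})$. Given this pair, \eqref{eq_phat} is an average of $S$ independent terms, each with mean $p_{t_{k,r}}$ by \eqref{eq_Z}. Since $|v^i_s|\le C_0$ and $\EE|(\Gamma^i)\transpose\bG|^2\le L^2d$,
\[
\|\hat p_{t_{k,r}}-p_{t_{k,r}}\|_2\le C_0L\sqrt{d/(S\tau_r)} .
\]
We have $\delta\sum_{r=1}^R\tau_r^{-1/2}\le2\sqrt h$ and $BKh\le T$. The total contribution of the $BK$ steps is thus at most
\[
2C_0L\sqrt{dBKT/S}\le C/q .
\]

\emph{Discretization error.} Fix one step, and put
\[
\eta_0=0,\qquad \eta_r=\int_{t_{k,r}}^{t_{k,r+1}}\EE|Z_t|^2\ud t\quad(1\le r\le R),\qquad \eta=\sum_{r=1}^R\eta_r .
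\]
By the martingale property, $\EE|Z_t|^2$ and $\eta_r$ are nondecreasing, and
\[
\int_{t_{k,r}}^{t_{k,r+1}}\EE|Z_t-Z_{t_{k,r}}|^2\ud t=\eta_r-\delta\,\EE|Z_{t_{k,r}}|^2\le\eta_r-\eta_{r-1}.
\]
The sum over $r\le R-\sqrt R$ is at most $\eta_{R-\sqrt R}\le\eta/\sqrt R$. The sum over the last $\sqrt R$ sub-steps is at most $\eta$, and these sub-steps have total length at most $h/\sqrt R$. The Cauchy--Schwarz inequality, applied to each part, yields
\[
\sum_{r=1}^R\int_{t_{k,r}}^{t_{k,r+1}}\|Z_t-Z_{t_{k,r}}\|_2\ud t\le2R^{-1/4}\sqrt{h\eta}.
\]
By \eqref{eq_rep}, the numbers $\eta$ sum to at most $C_0^2$ over all steps of all blocks. A second application of Cauchy--Schwarz bounds the total by $2C_0\sqrt T\,R^{-1/4}\le C/q$. Since $\|\Gamma^i\|_S\le L$, the theorem follows.
\end{proof}

\subsection{On the $\eps$-Nash Equilibrium}\label{sec_nash}

We can now state the main result.

\begin{thm}\label{thm_main}
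Under Assumption~\ref{assu}, there are constants $C_1,C_2$, depending only on $L$ and $T$, with the following property. Let $\eps\in(0,1/2]$ and $q=\lceil C_1/\eps\rceil$. Then, for all $N$, $n$ and $\bx_0$:
\begin{enumerate}[(1)]
\item The profile $\balpha^*$ is a subgame-perfect $\eps$-Nash equilibrium. Its actions at time $t$ depend only on the path of $\bX$ during the preceding $T\eps^2$ units of time.
\item Along any path, the actions of all players on $[0,T]$ are computed with at most
\[
\exp\big(C_2\,\eps^{-7}\log(d/\eps)\big)
\]
calls.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Deviations from time $0$.} Fix a player $i$ and a strategy $\beta$. The other players keep the same functionals of the path. Thus $\PP^{(\beta,\balpha^{*,-i})}$ has density
\[
\rho=\exp\Big(\int_0^T\psi_t\cdot\ud\bW_t-\frac12\int_0^T|\psi_t|^2\ud t\Big),\qquad \psi_t=\Gamma^i(\beta_t-\alpha^{*,i}_t),
\]
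with respect to $\PP$. Because $|\psi_t|\le2L$, we have $\|\rho\|_4\le e^{6L^2T}$, whatever the values of $N$ and $n$.

Under the new measure, $\bW$ has drift $\psi$. So \eqref{eq_rep} gives
\[
\EE[\rho\zeta]=\EE\zeta+\EE\Big[\rho\int_0^Tp_t\cdot(\beta_t-\alpha^{*,i}_t)\ud t\Big].
\]
The remaining stochastic integral has mean zero, since $\EE[\rho(\int_0^T|Z_t|^2\ud t)^{1/2}]<\infty$. As a functional of the path, the deviator's cost differs from $\xi$ only in the term $c^i$. Consequently,
\begin{equation}\label{eq_gain}
J^i_0(\balpha^*)-J^i_0(\beta,\balpha^{*,-i})=\EE[(1-\rho)(\xi-\zeta)]+\EE\Big[\rho\int_0^T\Delta_t\ud t\Big],
\end{equation}
where
\[
\Delta_t=p_t\cdot(\alpha^{*,i}_t-\beta_t)+c^i(t,\bX_t,\alpha^{*,i}_t)-c^i(t,\bX_t,\beta_t).
\]
The first term of \eqref{eq_gain} is at most $C/q$ by \eqref{eq_xizeta}. We split the second according to whether player $i$ is prescribed to respond.

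When she responds in block $b$, her action is $a^i(T_b,\bX_{T_b},\hat p_t)$. By \eqref{eq_a} and Assumption~\ref{assu}(3),
\[
\Delta_t\le2|p_t-\hat p_t|+2L\sqrt H+2|\Lambda^i(\bX_t-\bX_{T_b})| .
\]
Moreover, $\|\Lambda^i(\bX_t-\bX_{T_b})\|_2\le L(H+\sqrt H)$. By Theorem~\ref{thm_error} and Cauchy--Schwarz, these times contribute at most $C/q$.

At all other times we use $\Delta_t\le2|p_t|+2L$. These times consist of the windows, the repayment periods, and the steps in which she follows the forecast. Let $\lambda$ be their total length. By Theorem~\ref{thm_forecast},
\[
\|\lambda\|_2\le T\Big(\frac1R+\theta+\max_b\PP(E^i_b)^{1/2}\Big)\le\frac C{q^2}.
\]
H\"older's inequality and \eqref{eq_rep} bound their contribution by
\[
\|\rho\|_4\,\|\lambda\|_2^{1/2}\Big(\EE\int_0^T(2|p_t|+2L)^2\ud t\Big)^{1/2}\le\frac Cq .
\]
The gain \eqref{eq_gain} is therefore at most $C/q$.

\emph{Deviations from later times.} After $T_b$, the prescribed play depends only on $\bX_{T_b}$ and the later increments of $\bW$, and none of our estimates depends on the initial state. The same argument, conditioned on $\MCF_{T_b}$ and applied to the blocks $b,\dots,B-1$, gives
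\[
J^i_{T_b}(\beta,\balpha^{*,-i})\ge V^i_b(\bX_{T_b})-C/q .
\]
Now let $t\in(T_{b-1},T_b)$, and let $\rho'$ be the stochastic exponential of $\int_t^{T_b}\psi_s\cdot\ud\bW_s$. Then $\EE[(\rho'-1)^2\mid\MCF_t]\le e^{4L^2H}-1$. The running cost on $[t,T_b]$ is at most $2LH$ in absolute value under either profile. Hence
\[
J^i_t(\balpha^*)-J^i_t(\beta,\balpha^{*,-i})\le4LH+\EE\big[(1-\rho')V^i_b(\bX_{T_b})\mid\MCF_t\big]+\frac Cq\le\frac Cq .
\]
Choosing $C_1\ge4L$ large enough proves (1), since $H=T/q^2\le T\eps^2$.

\emph{Number of calls.} Let $Q_b$ be one plus the maximal number of calls made by $\Val_b$, so that $Q_B=2$. Within block $b$, define $Q'_k$ in the same way for $\Roll_k$, so that $Q'_K=Q_{b+1}$.

One invocation of $\Resp_{k,r}$ makes at most $SQ'_{k+1}$ calls, and $\Fore_k$ invokes it at most $M-1$ times. Thus $Q'_k\le MSQ'_{k+1}$. Playing or simulating the block takes at most
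\[
\sum_{k<K}(M+R)SQ'_{k+1}\le2KR(MS)^KQ_{b+1}
\]
calls. With $A=2KR(MS)^K+2$, we get $Q_b\le AQ_{b+1}$, and the whole play takes at most $4A^B$ calls. Finally, \eqref{eq_param} gives $\log(4A^B)\le Cq^7\log(dq)$, which proves (2).
\end{proof}

\begin{rem}
Apart from the calls, the procedures only draw Gaussian vectors, add vectors, and multiply by $\Gamma^i$ or its transpose. After enlarging $C_2$, this work is at most the bound in (2) times $nNd$. For private states with independent noises, the factor is $Nd$, so the work is linear in $N$. The equilibrium costs can be estimated by averaging independent outputs of $\Val_0(\bx_0)$.
\end{rem}

\begin{rem}
Observation of the other players is essential. Take any one-shot game with payoffs $u^i\colon\{-1,1\}^N\to[0,1]$, and set
\[
\ud X^i_t=\alpha^i_t\ud t+\sigma\ud W^i_t,\qquad |\alpha^i_t|\le1,\qquad X^i_0=0,\qquad T=1,
\]
with $c^i=f^i=0$ and $g^i(\bx)=-u^i(\operatorname{sign}\bx)$. Suppose each player saw only her own state. The terminal signs would then be independent, and each player could obtain either sign with probability $1-\Phi(-1/\sigma)$, where $\Phi$ is the standard normal distribution function. An $\eps$-Nash equilibrium would give an $(\eps+\Phi(-1/\sigma))$-Nash equilibrium of the one-shot game. For small fixed $\sigma$ and $\eps$, finding the latter takes $2^{\Omega(N)}$ evaluations \cite{Ru16}. When the whole state is observed, Theorem~\ref{thm_main} applies to the same game and uses a bounded number.
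\end{rem}

\section{A Lower Bound}\label{sec_lower}

We now show that an exponential dependence on a power of $1/\eps$ is unavoidable.

A \emph{solver} knows all the data except $\bm f$. At finitely many fixed times, it inspects the path so far, makes calls to $\bm f$, and chooses the strategies to be followed until the next of these times. It may use a random seed. It \emph{succeeds} on a game if the resulting profile is an $\eps$-Nash equilibrium with probability at least $2/3$ over the seed. Subgame perfection is not required. This definition includes our algorithm, as well as any method that trains feedback policies before the game starts.

\begin{thm}\label{thm_lower}
Let $T=1$, $d=1$ and $L=4$. For all sufficiently small $\eps$, there is a family of games that satisfy Assumption~\ref{assu}, have $n,N\le\eps^{-2}$, and differ only in $\bm f$, with the following property. Any solver that succeeds on every game of the family makes at least $2^{\eps^{-1/43}}$ calls in the worst case.
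\end{thm}

\begin{proof}
Let $D=\lfloor\eps^{-1/42}\rfloor$. The constants in $O(\cdot)$ below are absolute. We hide secrets in a tree of depth $D$, so that the secret of a node is revealed only to someone who knows the secrets of two of its children. We then show that, in equilibrium, the players must know secrets at the top of the tree.

\medskip
\emph{Step 1: the games.} Take $\bx_0=0$, $\Sigma=I$, $\bm g=0$ and $\MCA^i=[-1,1]$. Each player controls a private coordinate, $\ud X^i_t=\alpha^i_t\ud t+\ud W^i_t$, and there is one uncontrolled coordinate $X^0=W^0$. Write $[x]$ for the projection of $x$ onto $[-D,D]$. Divide $[0,1]$ into consecutive intervals
\[
I_1,I_1',I_2,I_2',\dots,I_D,I_D',I_{D+1}
\]
of length $\ell=1/(2D+1)$. The players come in groups of size $D^{42}$, and a bar denotes an average over a group.

For each $k\le D$ there is a group of \emph{recorders}. They have $f^i=0$ and
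\[
c^i(t,\bx,u)=(u-\kappa_k(t)[x^0])^2,\qquad \kappa_k(t)=D^{-3}\sin\big(2\pi(t-\inf I_k')/\ell\big)\mathbf 1_{I_k'}(t).
\]
Since $\int\kappa_k=0$, the variable $G_k=\int\kappa_k(t)X^0_t\ud t$ is independent of the past before $I'_k$ and is known at the end of $I_k'$. It is a centered Gaussian with standard deviation of order $D^{-9/2}$.

Divide $\RR$ into $8D$ intervals that are equally likely for $G_k$, and let $\iota(x)$ be the index of the interval containing $x$. Define
\[
\omega_k=\iota(G_k),\qquad \nu_k=(\omega_1,\dots,\omega_k),\qquad v_k(\bx)=(\iota(\bar x^1),\dots,\iota(\bar x^k)),
\]
where $\bar x^k$ is the average coordinate of the $k$th group of recorders. Thus $\nu_k$ is a random node at depth $k$ of the $8D$-ary tree, and $v_k(\bx)$ is the node that the recorders display. The root is $\nu_0$.

Every node $v$ at depth $1,\dots,D$ carries a \emph{secret} $s_v\in\{-1,1\}^{2D}$. The secrets index the family of games.

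For each $k\le D$, $j\le8D$ and $l\le2D$ there is a group of \emph{guessers}. The \emph{vote} of a group is the sign of its average action. For fixed $(k,j)$, the $2D$ votes form a vector $\pi^{k,j}(\balpha)$, which is a guess at the secret of the $j$th child of a node at depth $k-1$.

For a node $v$ at depth $k<D$, set $O_v(\balpha)=1$ if $\pi^{k+1,j}(\balpha)=s_{vj}$ for at least two values of $j$, and $O_v(\balpha)=0$ otherwise. For a leaf, set $O_v=1$. We say that $v$ is \emph{opened} when $O_v=1$. A guesser $i$ of the group $(k,j,l)$ has $c^i=0$ and
\[
f^i(t,\bx,\balpha^{-i})=-D^{-1}[x^i]\,s_{v,l}\,O_v(\balpha)\,\mathbf 1\{t\in I_{k+1},\ \iota(\bar x^k)=j\},\qquad v=v_k(\bx).
\]
For large $D$, Assumption~\ref{assu} holds with $L=4$ and $\Lambda^i\bx=4x^0$. Also $N<n\le17D^{45}+1\le\eps^{-2}$.

\medskip
\emph{Step 2: the recorders display the right node.} Fix the secrets and an $\eps$-Nash equilibrium $\balpha$, and let $\PP$ be its law. A recorder can secure zero cost, so
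\[
\EE\int_0^1(\alpha^i_t-\kappa_k(t)[X^0_t])^2\ud t\le\eps\le D^{-42}.
\]
The average noise of a group has $L^2$ norm at most $D^{-21}$, and the effect of the projection is exponentially small. Hence $\|\bar X^k_t-G_k\|_2=O(D^{-21})$ for $t\ge\sup I'_k$.

This difference exceeds $D^{-16}$ with probability $O(D^{-10})$. The probability that $G_k$ lies within $D^{-16}$ of an endpoint of one of the $8D$ intervals is also $O(D^{-10})$. A union bound gives
\begin{equation}\label{eq_read}
\PP(v_k(\bX_t)\ne\nu_k)=O(D^{-9}),\qquad t\in I_{k+1}.
\end{equation}

\medskip
\emph{Step 3: the root is opened.} Fix a group $(k,j,l)$. Let $t_0=\inf I_k$, and let $\varsigma$ be the $l$th bit of the secret of the $j$th child of $\nu_{k-1}$. This bit is $\MCF_{t_0}$-measurable. Consider the deviation in which a member $i$ of the group plays $\varsigma$ from time $t_0$ on. Its density process $\rho^i$ is the stochastic exponential of $\int_{t_0}^\cdot(\varsigma-\alpha^i_s)\ud W^i_s$, and is bounded in $L^4$ by an absolute constant.

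Put $\chi_t=\mathbf 1\{\omega_k=j\}\,O_{\nu_k}(\balpha_t)$. For $t\in I_{k+1}$, we have $-Df^i=\varsigma X^i_t\chi_t$ unless $v_k(\bX_t)\ne\nu_k$ or $|X^i_t|>D$. In those cases the two sides differ by at most $2|X^i_t|\le2+2|W^i_t|$. By \eqref{eq_read} and Cauchy--Schwarz, the equilibrium inequality for this deviation becomes
\begin{equation}\label{eq_dev}
\int_{I_{k+1}}\EE\big[(\rho^i_t-1)\,\varsigma X^i_t\,\chi_t\big]\ud t\le D\eps+\ell\,O(D^{-9/2}).
\end{equation}
It\^o's formula gives
\[
(\rho^i_t-1)\,\varsigma X^i_t=\int_{t_0}^t(1-\varsigma\alpha^i_s)\ud s+\mathcal R^i_t,
\]
where
\[
\mathcal R^i_t=\int_{t_0}^t(\rho^i_s-1)\ud s+\varsigma\int_{t_0}^t\big(\rho^i_s-1+X^i_s\rho^i_s(\varsigma-\alpha^i_s)\big)\ud W^i_s .
\]
For fixed $t$, both terms of $\mathcal R^i_t$ are stochastic integrals against $W^i$; for the first, use Fubini's theorem. The variables $\mathcal R^i_t$ are therefore orthogonal for different $i$. They are bounded in $L^2$, so $\|\bar{\mathcal R}_t\|_2=O(D^{-21})$.

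Now average \eqref{eq_dev} over the group, noting that $\chi_t$ does not depend on $i$. The quantity $1-\varsigma\bar\alpha_s$ is nonnegative, and is at least $1$ when the vote differs from $\varsigma$. Let $\tau_1,\dots,\tau_{D+1}$ be uniform times in $I_1,\dots,I_{D+1}$, independent of each other and of the play. Dividing by $\ell^2$, we obtain
\begin{equation}\label{eq_vote}
\PP\big(\chi_{\tau_{k+1}}=1\text{ and the vote at time $\tau_k$ differs from }\varsigma\big)=O(D^{-7/2}).
\end{equation}

Let $P_k=\PP(O_{\nu_k}(\balpha_{\tau_{k+1}})=1)$, so that $P_D=1$. Summing \eqref{eq_vote} over the $16D^2$ pairs $(j,l)$ yields
\[
P_k\le\PP\big(\pi^{k,\omega_k}(\balpha_{\tau_k})=s_{\nu_k}\big)+O(D^{-3/2}).
\]
The index $\omega_k$ is uniform and independent of the past before $I_k'$. The probability on the right is thus the expected fraction of correct guesses at time $\tau_k$. This fraction is at most $1/(8D)$ unless $\nu_{k-1}$ is opened. Hence
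\[
P_k\le P_{k-1}+\frac1{8D}+O(D^{-3/2}).
\]
Summing over $k$ gives $P_0\ge3/4$ for large $D$.

\medskip
\emph{Step 4: opening the root takes many calls.} Draw the secrets independently and uniformly. Suppose that a solver succeeds on every game with fewer than $2^D$ calls. The dynamics do not involve the secrets, so we can simulate its play up to time $\tau_1$ with no further calls. By Step 3, the guesses $\pi^{1,j}(\balpha_{\tau_1})$ then open the root with probability at least $\frac23\cdot\frac34=\frac12$.

A call to $\bm f$ depends on the secrets only through $O_v(\balpha)s_v$, for a single node $v$ determined by the arguments of the call. It can therefore be answered by the following stronger oracle. An \emph{attempt} names a node and, unless the node is a leaf, guesses the secrets of its children. The oracle reports which guesses are correct, and reveals the node's secret if the node is opened. Counting the final guesses at the root, there are at most $2^D$ attempts.

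Call a guess \emph{blind} if the secret in question has not been revealed earlier. Consider a modified oracle that declares every blind guess wrong. In a run against it, each unrevealed secret is independent of the transcript, so each blind guess is in fact correct with probability at most $4^{-D}$. The runs against the two oracles agree until the first correct blind guess. Thus a correct blind guess occurs with probability at most $8D\cdot2^D\cdot4^{-D}$.

If none occurs, an internal node is opened only after two of its children have been opened. Opening the root then requires $2^D$ distinct leaves to be opened, each by its own call, which is impossible. So the root is opened with probability at most $8D\,2^{-D}<1/2$, a contradiction. Since $D\ge\eps^{-1/43}$ for small $\eps$, the theorem follows.
\end{proof}

\section{Conclusion}\label{sec_conc}

For games with bounded drift controls, nondegenerate Brownian noise and arbitrary bounded state costs, we proved two results. 1. A subgame-perfect $\eps$-Nash equilibrium can be computed with a number of evaluations that is independent of the number of players. 2. This number must grow exponentially in a power of $1/\eps$. Together they show that the difficulty of these games is governed by the required accuracy.

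Three questions remain. The first is the correct exponent, which lies between $1/43$ and $7$; we have not optimized either bound. The second is whether Theorem~\ref{thm_main} extends to unbounded controls and state-dependent dynamics, where exact repayment is harder to arrange. The third is whether the memory of length $O(\eps^2)$ can be removed, or whether Markovian $\eps$-Nash equilibria are intrinsically harder to compute.

\begin{thebibliography}{99}\small
\bibitem{AnAnLj} A. Andersson, K. Andersson and P. Ljung. Convergence of fictitious play for fully coupled FBSDEs in finite-player stochastic differential games. arXiv:2607.08861, 2026.
\bibitem{Av} Y. Averboukh. Approximate public-signal correlated equilibria for nonzero-sum differential games. \emph{SIAM J. Control Optim.}, 57, 2019.
\bibitem{Ba} Y. Babichenko. Query complexity of approximate Nash equilibria. \emph{J. ACM}, 63, 2016.
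\bibitem{BeVa} E. Bernstein and U. Vazirani. Quantum complexity theory. \emph{SIAM J. Comput.}, 26, 1997.
\bibitem{Br} G. W. Brown. Iterative solution of games by fictitious play. In \emph{Activity Analysis of Production and Allocation}. Wiley, 1951.
\bibitem{CiJaRe} M. Cirant, J. Jackson and D. F. Redaelli. A non-asymptotic approach to monotone stochastic differential games with many players. arXiv:2505.01526, 2025.
\bibitem{CiRe1} M. Cirant and D. F. Redaelli. Some remarks on linear-quadratic closed-loop games with many players. arXiv:2401.06534, 2024.
\bibitem{CiRe2} M. Cirant and D. F. Redaelli. A priori estimates and large population limits for some nonsymmetric Nash systems with semimonotonicity. arXiv:2406.10822, 2024.
\bibitem{DaDaFiGo} Y. Dagan, C. Daskalakis, M. Fishelson and N. Golowich. From external to swap regret 2.0: an efficient reduction for large action spaces. In \emph{STOC}, 2024.
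\bibitem{FoGoKa} D. J. Foster, N. Golowich and S. M. Kakade. Hardness of independent learning and sparse equilibrium computation in Markov games. arXiv:2303.12287, 2023.
\bibitem{HalHar} S. Hallgren and A. W. Harrow. Superpolynomial speedups based on almost any quantum circuit. In \emph{ICALP}, 2008.
\bibitem{HaLePe} S. Hamad\`ene, J.-P. Lepeltier and S. Peng. BSDEs with continuous coefficients and stochastic differential games. In \emph{Backward Stochastic Differential Equations}. Longman, 1997.
\bibitem{HaHu} J. Han and R. Hu. Deep fictitious play for finding Markovian Nash equilibrium in multi-agent games. In \emph{Mathematical and Scientific Machine Learning}, pages 221--245. PMLR, 2020.
\bibitem{HaHuLo} J. Han, R. Hu and J. Long. Convergence of deep fictitious play for stochastic differential games. \emph{Front. Math. Finance}, 1, 2022. arXiv:2008.05519.
\bibitem{HuJeKr} M. Hutzenthaler, A. Jentzen and T. Kruse. Overcoming the curse of dimensionality in the numerical approximation of parabolic partial differential equations with gradient-dependent nonlinearities. \emph{Found. Comput. Math.}, 22, 2022.
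\bibitem{HuNg} M. Hutzenthaler and T. A. Nguyen. Full history recursive multilevel Picard approximations suffer from the curse of dimensionality for the Hamilton--Jacobi--Bellman equation of a stochastic control problem. arXiv:2506.23969, 2025.
\bibitem{KeMaNg} M. Kearns, Y. Mansour and A. Y. Ng. A sparse sampling algorithm for near-optimal planning in large Markov decision processes. \emph{Mach. Learn.}, 49, 2002.
\bibitem{KrSu} N. N. Krasovskii and A. I. Subbotin. \emph{Game-Theoretical Control Problems}. Springer, 1988.
\bibitem{La} D. Lacker. On the convergence of closed-loop Nash equilibria to the mean field game limit. \emph{Ann. Appl. Probab.}, 30, 2020.
\bibitem{PeRu} B. Peng and A. Rubinstein. Fast swap regret minimization and applications to approximate correlated equilibria. In \emph{STOC}, 2024.
\bibitem{Pi} I. Pinelis. Optimum bounds for the distributions of martingales in Banach spaces. \emph{Ann. Probab.}, 22, 1994.
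\bibitem{PlZh} P. Plank and Y. Zhang. Learning distributed equilibria in linear-quadratic stochastic differential games: an $\alpha$-potential approach. arXiv:2602.16555, 2026.
\bibitem{Ru16} A. Rubinstein. Settling the complexity of computing approximate two-player Nash equilibria. In \emph{FOCS}, 2016.
\bibitem{Ru18} A. Rubinstein. Inapproximability of Nash equilibrium. \emph{SIAM J. Comput.}, 47, 2018.
\bibitem{YaGoHe} B. Yardim, A. Goldman and N. He. When is mean-field reinforcement learning tractable and relevant? arXiv:2402.05757, 2024.
\bibitem{ZhAnFaSa} B. H. Zhang, I. Anagnostides, G. Farina and T. Sandholm. Efficient $\Phi$-regret minimization with low-degree swap deviations in extensive-form games. In \emph{NeurIPS}, 2024.
\end{thebibliography}

\end{document}
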